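# Ellis's problem and the role of metrizability in topological dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every topologically transitive, pointwise almost periodic action on a compact Hausdorff space is minimal. This solves a problem of R. Ellis from the 1970s. The proof rests on a transfinite substitute for the Baire category theorem. With the same tool we show, without metrizability, that every non-PI extension of minimal flows has Li–Yorke pairs, and that a minimal flow with fewer than $2^{\aleph_1}$ minimal left ideals is PI. The method also shows that a prime C\*-algebra with $T_1$ primitive spectrum is simple. In the opposite direction, we show that the Veech structure theorem fails for point-distal extensions of non-metrizable flows.

## 1. Introduction

Phase spaces are nonempty compact Hausdorff spaces. The acting monoid or group $T$ is arbitrary, and we regard it as discrete. A *flow* is an action of a group. All proofs are in ZFC.

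An action on $X$ is *topologically transitive* if for all nonempty open $U,V$ there is $t\in T$ with $tU\cap V\ne\emptyset$. A set $Z$ is *invariant* if $TZ\subseteq Z$. A point is *almost periodic* if its orbit closure is minimal.

### 1.1. Ellis's problem

> **Problem (Ellis).** Is every topologically transitive, pointwise almost periodic action minimal?

See [EE, p. 263] and [Dai, Remark 1.7]. The latter records it as an important open problem from the 1970s.

For metrizable $X$, Baire's theorem gives a dense orbit, so the answer is yes. In general a topologically transitive flow need not have a dense orbit, even when its periodic points are dense [Dai, Example 6.1]. The answer was also known to be yes in the following cases, all surveyed in [Dai, Remark 1.7]:

- $T$ is countable [EE, Prop. 4.23], or is σ-compact and acts continuously;
- $X$ is distal [El78, Prop. 1.9], or is a distal extension of a minimal system;
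- $X$ is a weakly, locally, or pointwise regularly almost periodic flow.

The first two cases use Ellis's reduction to countable subgroups and metrizable factors. That reduction does not settle the general case, because almost periodicity need not pass to subgroups. We solve the problem in full and prove more.

**Theorem A.** *Let a monoid $T$ act topologically transitively, by continuous maps, on a compact Hausdorff space $X$.*

1. *If every point is almost periodic, then $X$ is minimal.*
2. *More generally, if there is a finite bound on the lengths of chains $\overline{Tx_0}\subsetneq\dots\subsetneq\overline{Tx_n}$, then some orbit is dense.*

### 1.2. Non-PI extensions

Let $\pi:X\to Y$ be an extension of minimal flows. Write
$$R^n_\pi=\{(x_1,\dots,x_n):\pi x_1=\dots=\pi x_n\},\qquad R_\pi=R_\pi^2.$$
A pair is *proximal* if its orbit closure meets the diagonal $\Delta$. Let $P_\pi$ be the set of proximal pairs in $R_\pi$, and let $E(X)$ be the enveloping semigroup.

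The extension $\pi$ is *PI* if some minimal proximal extension of $X$ is built over $Y$ by a transfinite tower of proximal and equicontinuous extensions [EGS]. The flow $X$ is PI if its map to a point is PI.

For metrizable flows, Dai showed that non-PI extensions are Li–Yorke chaotic [Dai, Theorem 5.1]. Glasner showed that a metrizable minimal flow is PI if $E(X)$ has finitely many minimal left ideals [Gl75]. McMahon weakened "finitely many" to "fewer than $2^{\aleph_1}$" [Mc], and E. and Y. Glasner weakened it to "fewer than $2^{\mathfrak c}$" [GG]. Metrizability is used to produce points with dense orbit. The next theorem does without it.

**Theorem B.** *Let $\pi:X\to Y$ be any non-PI extension of minimal flows.*

1. *The orbit closure of some pair in $P_\pi$ contains a minimal set disjoint from $\Delta$.*
2. *$P_\pi$ is not an equivalence relation.*
3. *$E(X)$ has at least $2^{\aleph_1}$ minimal left ideals.*

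The pair in (1) is a Li–Yorke pair for $\pi$ in the strong sense of [Dai, Definition 4.1a]. In this generality we do not obtain uncountable scrambled sets or the bound $2^{\mathfrak c}$.

### 1.3. The Veech structure theorem

An extension is *point-distal* if some point is proximal to no other point of its fibre. The Veech structure theorem implies that point-distal extensions of metrizable minimal flows are PI [Ve70, El73, Ve77]. McMahon and Nachman removed metrizability when $Y$ is a point [MN]. McMahon and Wu removed it for distal extensions [MW]. We show that the common generalization of these two theorems is false.

**Theorem C.** *For a suitable group $T$ there is an open extension $\pi:X\to Y$ of minimal flows with the following properties.*

1. *For a dense set of $y\in Y$, the fibre $\pi^{-1}(y)$ is a Cantor set in which no two distinct points are proximal.*
2. *Every $R^n_\pi$ is topologically transitive and has a dense set of almost periodic points.*

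*In particular, $\pi$ is point-distal and is not PI.*

Thus the Li–Yorke pairs of Theorem B can be absent from a dense set of fibres.

### 1.4. C\*-algebras

Separable prime C\*-algebras are primitive [Di60]. Weaver answered Dixmier's question by showing that this fails without separability [We]. Our method gives a positive result with no separability assumption.

**Theorem D.** *A prime C\*-algebra in which every primitive ideal is maximal is simple.*

## 2. Proof of Theorem A

Let $\kappa$ be an infinite cardinal. A **$\kappa$-set** in a compact Hausdorff space is a nonempty closed set that is an intersection of at most $\kappa$ open sets. We use two elementary facts.

**(K1)** If $Z$ is closed and $x\notin Z$, then $x$ lies in an $\aleph_0$-set disjoint from $Z$. Take a level set of a Urysohn function.

**(K2)** A $\kappa$-set $F$ has a neighbourhood base consisting of at most $\kappa$ open sets. Indeed, write $F=\bigcap_{i<\kappa}U_i$ with $U_i$ open, and choose open $V_i$ with $F\subseteq V_i\subseteq\overline{V_i}\subseteq U_i$. By compactness, the finite intersections of the $V_i$ form such a base.

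For the rest of this section, a monoid $T$ acts topologically transitively on $X$. Call a subset of $X$ **$\kappa$-small** if it is a union of at most $\kappa$ proper closed invariant sets. By topological transitivity, proper closed invariant sets are nowhere dense. So by Baire's theorem $X$ is not $\aleph_0$-small.

**Lemma 1.** *If $F$ is a $\kappa$-set, then*
$$\operatorname{Av}(F)=\{x\in X:\overline{Tx}\cap F=\emptyset\}$$
*is $\kappa$-small.*

*Proof.* Let $(V_i)_{i<\kappa}$ be an open neighbourhood base of $F$. The set $Z_i=\{x:Tx\cap V_i=\emptyset\}$ is closed and invariant. It is proper because it misses $V_i$. An orbit closure misses $F$ exactly when it misses some $V_i$. Hence $\operatorname{Av}(F)=\bigcup_i Z_i$. ∎

The next proposition is the key step. It finds one cardinal $\lambda$ that is large enough to describe a closed subset of a proper subsystem, and small enough for Baire's theorem to hold for $\lambda$ invariant sets. Descending through closed sets of small character is a classical device, familiar from the Čech–Pospíšil theorem.

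**Proposition 2.** *Let $\mu$ be an infinite cardinal such that $X$ is not $\mu$-small. Let $S$ be $\mu$-small, and suppose that some point outside $S$ has a non-dense orbit. Then there are a cardinal $\lambda\ge\mu$, a proper closed invariant set $Z$, and a $\lambda$-set $F\subseteq Z\setminus S$ such that $X$ is not $\lambda$-small.*

*Proof.* Let $\lambda\ge\mu$ be the least cardinal for which some $\lambda$-set $F$ is disjoint from $S$ and is contained in a proper closed invariant set $Z$. Such a cardinal exists: a point outside $S$ with non-dense orbit forms a $\kappa$-set for large $\kappa$.

We show that $X$ is not $\lambda$-small. If $\lambda=\mu$, this is the hypothesis. So let $\lambda>\mu$, and let $(Z_\alpha)_{\alpha<\lambda}$ be proper closed invariant sets. We construct a decreasing sequence $(F_\alpha)_{\alpha<\lambda}$ of subsets of $X\setminus S$ such that
$$F_\alpha\text{ is a }(\mu+|\alpha|)\text{-set},\qquad F_{\alpha+1}\cap Z_\alpha=\emptyset .$$

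- *Start.* Choose a point outside $S$. Apply (K1) to this point and each of the at most $\mu$ closed sets making up $S$, and intersect. This gives $F_0$.
- *Successor step.* Since $\mu\le\mu+|\alpha|<\lambda$, the minimality of $\lambda$ gives $F_\alpha\not\subseteq Z_\alpha$. Choose $x\in F_\alpha\setminus Z_\alpha$. Let $F_{\alpha+1}$ be the intersection of $F_\alpha$ with an $\aleph_0$-set that contains $x$ and misses $Z_\alpha$.
- *Limit step.* Put $F_\alpha=\bigcap_{\beta<\alpha}F_\beta$. This set is nonempty by compactness, and it is an intersection of at most $\mu+|\alpha|$ open sets.

By compactness, $\bigcap_{\alpha<\lambda}F_\alpha$ is nonempty. It misses every $Z_\alpha$, so the $Z_\alpha$ do not cover $X$. ∎

**Proof of Theorem A(1).** Suppose that $X$ is not minimal. Apply Proposition 2 with $\mu=\aleph_0$ and $S=\emptyset$ to obtain $\lambda$, $Z$ and $F$. By Lemma 1, the set $Z\cup\operatorname{Av}(F)$ is $\lambda$-small, so some point $x$ lies outside it.

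The set $\overline{Tx}\cap Z$ is closed and invariant. It is nonempty because $\overline{Tx}$ meets $F$, and it does not contain $x$. Hence $\overline{Tx}$ is not minimal, and $x$ is not almost periodic. ∎

**Proof of Theorem A(2).** Suppose that no orbit is dense. We construct infinite cardinals $\lambda_n$ and $\lambda_n$-small sets $S_n$ such that:

- $X$ is not $\lambda_n$-small;
- for every $x\notin S_n$, the set $\overline{Tx}$ is the largest member of a chain of $n+1$ distinct orbit closures.

Start with $\lambda_0=\aleph_0$ and $S_0=\emptyset$. Given $\lambda_n$ and $S_n$, Proposition 2 provides a cardinal $\lambda_{n+1}\ge\lambda_n$, a proper closed invariant set $Z$, and a $\lambda_{n+1}$-set $F\subseteq Z\setminus S_n$. Put
$$S_{n+1}=S_n\cup Z\cup\operatorname{Av}(F).$$
This set is $\lambda_{n+1}$-small, and $X$ is not. If $x\notin S_{n+1}$, choose $y\in\overline{Tx}\cap F$. Then $y\notin S_n$. Also $\overline{Ty}\subseteq Z$ and $x\notin Z$, so $\overline{Ty}\subsetneq\overline{Tx}$. This completes the induction.

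Since $S_n\ne X$ for every $n$, there are arbitrarily long chains. ∎

## 3. Proof of Theorem B

From now on $T$ is a group. In this section $\pi:X\to Y$ is a non-PI extension of minimal flows, and $E=E(X)$.

### 3.1. Standard facts

Let $M$ be the universal minimal flow, and fix a factor map $\gamma:M\to X$. None of the following facts requires metrizability. For (E) and (U), see [Au].

**(E)** The semigroup $E$ acts coordinatewise on every power of $X$, and the orbit closure of a point $w$ is $Ew$. Every left ideal of $E$ contains a minimal left ideal. If $\mathcal I$ is a minimal left ideal, then $\mathcal Iw$ is a minimal set, and every point of $X$ is fixed by some idempotent of $\mathcal I$.

**(U)** If $(m,m')\in M^2$ is almost periodic, then $m'=\alpha m$ for some $\alpha\in\operatorname{Aut}(M)$.

**(S)** The map $\pi\gamma$ factors through an open extension $\theta:M\to N$ such that:

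- $R^2_\theta$ is topologically transitive;
- every $R^n_\theta$ has a dense set of almost periodic points;
- the group $H=\{\alpha\in\operatorname{Aut}(M):\theta\alpha=\theta\}$ contains an element $\alpha$ with $\gamma\alpha\ne\gamma$.

Statement (S) is the Ellis–Glasner–Shapiro structure theorem applied to $\pi\gamma$; see [EGS], [Ve77], or [Dai, 3.1–3.3 and 3.6]. The proximal extension of $M$ in that theorem is an isomorphism, because $M$ is universal. The map $\theta$ is the resulting RIC weakly mixing extension. The group $H$ is the last term of the transfinite derived series of the Ellis group of $Y$. The extension $\pi$ is PI if and only if $\gamma\alpha=\gamma$ for all $\alpha\in H$ [Au, Theorem 14.23], which gives the third item.

For a nonempty set $I$, let $R^I\subseteq M^I$ consist of the tuples whose coordinates all have the same image under $\theta$.

**Lemma 3.** *The flow $R^I$ is topologically transitive and has a dense set of almost periodic points. Its minimal subsets are the sets*
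$$L_b=\{(b_im)_{i\in I}:m\in M\},\qquad b\in H^I.$$

*Proof.* Each $L_b$ is a copy of $M$, so it is minimal. Conversely, let $(m_i)\in R^I$ be almost periodic, and let $m$ be one of its coordinates. By (U), $m_i=b_im$ with $b_i\in\operatorname{Aut}(M)$. The maps $\theta b_i$ and $\theta$ agree at $m$, hence everywhere. So $b_i\in H$.

For finite $I$ we prove topological transitivity by induction. Let $O,O'\subseteq R^{n+1}$ be nonempty and open. Since $\theta$ is open, their projections to $R^n$ are open. Since $R^n$ is topologically transitive with dense almost periodic points, some $L_b\subseteq R^n$ meets both projections. The preimage of $L_b$ in $R^{n+1}$ is isomorphic to $R^2$, and it meets both $O$ and $O'$. So $tO\cap O'\ne\emptyset$ for some $t$.

For infinite $I$, every basic open set is pulled back from some $R^J$ with $J$ finite. The projection to $R^J$ is onto, and almost periodic points lift by repeating a coordinate. Both remaining assertions follow. ∎

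### 3.2. A flow isomorphic to its relative powers

Define $\Phi:R^I\to X^{I\times H}$ by
$$\Phi(m)(i,\alpha)=\gamma(\alpha m_i),$$
and put $W_I=\Phi(R^I)$. All coordinates of a point of $W_I$ lie in a single fibre of $\pi$.

Let $W=W_{\omega_1}$. For a nonempty set $J$, let $W^{(J)}=W_{\omega_1\times J}$, regarded as a closed invariant subset of $W^J$.

Each $b\in H^{\omega_1}$ induces an automorphism $\Phi(m)\mapsto\Phi(bm)$ of $W$. It is well defined because it is a permutation of coordinates:
$$\Phi(bm)(i,\alpha)=\Phi(m)(i,\alpha b_i).$$
Let $\Gamma$ be the group of these automorphisms. We record five properties.

**(W1)** $W$ is topologically transitive and has a dense set of almost periodic points. The group $\Gamma$ permutes its minimal subsets transitively.

**(W2)** $W$ is not minimal.

**(W3)** $W^{(J)}\cong W$ whenever $1\le|J|\le\aleph_1$.

**(W4)** If $(w_j)\in W^{(J)}$ and $\sigma:J'\to J$ is any map, then $(w_{\sigma(j)})\in W^{(J')}$. In particular, the coordinate projections between these flows are onto.

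**(W5)** If $w\in W$ and $b_j\in\Gamma$ for $j\in J$, then $(b_jw)_{j\in J}\in W^{(J)}$.

Property (W1) follows from Lemma 3. For (W2), consider the points of $W$ whose coordinates $(0,\mathrm{id})$ and $(1,\mathrm{id})$ agree. They form a nonempty closed invariant set, which is proper by the third item of (S). Property (W3) holds because $|\omega_1\times J|=\aleph_1$. The last two properties follow from the definitions.

**Proposition 4.** *There are closed invariant sets $Z_1,\dots,Z_r\subseteq W$ with empty intersection, and points $w_\xi\in W$ for $\xi<\omega_1$, with the following property. For every $f:\omega_1\to\{1,\dots,r\}$ there is $p_f\in E$ such that*
$$p_fw_\xi\in Z_{f(\xi)}\qquad\text{for all }\xi<\omega_1.$$

*Proof.* Apply Proposition 2 to $W$ with $\mu=\aleph_0$ and $S=\emptyset$. We obtain a $\lambda$-set $F$ inside a proper closed invariant set $Z$, such that $W$ is not $\lambda$-small.

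By (W1), the set $Z$ misses some minimal set, and so every minimal set is missed by some $bZ$ with $b\in\Gamma$. Hence $\bigcap_{b\in\Gamma}bZ=\emptyset$. By compactness, there are $b_1,\dots,b_r\in\Gamma$ such that the sets $Z_j=b_jZ$ have empty intersection.

For $k\ge1$ and $e:\{1,\dots,k\}\to\{1,\dots,r\}$, put
$$F_e=W^{(k)}\cap\big(b_{e(1)}F\times\dots\times b_{e(k)}F\big).$$
By (W5) this set is nonempty, so it is a $\lambda$-set in $W^{(k)}$. By Lemma 1, there is a family $\mathcal N_k$ of at most $\lambda$ proper closed invariant subsets of $W^{(k)}$ whose union contains all the sets $\operatorname{Av}(F_e)$.

*Claim.* There is $(w_\xi)\in W^{(\omega_1)}$ such that $(w_{\xi_1},\dots,w_{\xi_k})\notin\bigcup\mathcal N_k$ for all $k$ and all distinct $\xi_1,\dots,\xi_k$.

Suppose first that $\lambda\ge\aleph_1$. Pull back the members of all the $\mathcal N_k$ along all projections onto $k$ distinct coordinates. This gives at most $\aleph_1\cdot\lambda=\lambda$ proper closed invariant subsets of $W^{(\omega_1)}$. By (W3) they do not cover $W^{(\omega_1)}$, and the claim follows.

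Now suppose that $\lambda=\aleph_0$. We use Mycielski's splitting argument [My]. Enumerate the members of all the families as $N_n\subseteq W^{(k_n)}$, $n<\omega$. We construct open sets $U_s\subseteq W$, indexed by finite binary words, such that for every $l$:

- (a) $\prod_{s\in2^l}U_s$ meets $W^{(2^l)}$;
- (b) $\overline{U_{s0}}\cup\overline{U_{s1}}\subseteq U_s$ for $s\in 2^l$;
- (c) $U_{s_1}\times\dots\times U_{s_{k_n}}$ misses $N_n$ whenever $n<l$ and $s_1,\dots,s_{k_n}\in2^l$ are distinct.

Start with $U_\emptyset=W$. Given level $l$, the box in which each $U_s$ is repeated twice meets $W^{(2^{l+1})}$, by (W4). The finitely many conditions in (c) at level $l+1$ correspond to proper closed invariant subsets of $W^{(2^{l+1})}$. These are nowhere dense, so some point of $W^{(2^{l+1})}$ in the box avoids them all. Sufficiently small neighbourhoods of its coordinates form level $l+1$.

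Choose distinct branches $\sigma_\xi\in2^\omega$ for $\xi<\omega_1$. The closed sets
$$\{(w_\xi)\in W^{(\omega_1)}:w_\xi\in\overline{U_{\sigma_\xi|l}}\text{ for all }\xi\}$$
decrease with $l$. They are nonempty by (a) and (W4). By (b) and (c), any point in their intersection satisfies the claim.

Finally, fix $f$. By the claim, the orbit closure of each tuple $(w_{\xi_1},\dots,w_{\xi_k})$ with distinct indices meets every $F_e$. Therefore the closed sets $\{p\in E:pw_\xi\in Z_{f(\xi)}\}$, for $\xi<\omega_1$, have the finite intersection property. Take $p_f$ in their intersection. ∎

### 3.3. Conclusion of the proof

For each $f$, choose a minimal left ideal $\mathcal I_f\subseteq Ep_f$. Then
$$\mathcal I_fw_\xi\subseteq Z_{f(\xi)}\qquad\text{for all }\xi<\omega_1.\tag{$*$}$$
The idea of distinguishing minimal ideals by their action on a long tuple comes from [Mc] and [GG].

**Part (3).** We use Hausdorff's independent functions. Identify the index set $\omega_1$ with the set of pairs $(s,c)$, where $s\subseteq\omega_1$ is finite and $c:\mathcal P(s)\to\{1,\dots,r\}$. For $A\subseteq\omega_1$, put $f_A(s,c)=c(A\cap s)$.

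If $A_1,\dots,A_r$ are distinct, there is an index $\xi$ with $f_{A_j}(\xi)=j$ for all $j$. By $(*)$ and $\bigcap_jZ_j=\emptyset$, the ideals $\mathcal I_{f_{A_j}}$ cannot all coincide. So the map $A\mapsto\mathcal I_{f_A}$ is finite-to-one. This proves (3).

**Part (1).** Put $w=w_0$. By $(*)$, there are minimal left ideals $\mathcal I,\mathcal I'$ such that the minimal sets $\mathcal Iw$ and $\mathcal I'w$ are distinct, and hence disjoint.

The coordinates of $w$ lie in one fibre of $\pi$. Choose an idempotent $u\in\mathcal I$ that fixes a point of this fibre. Then $u$ maps the fibre into itself.

Take $p\in\mathcal I'$. Since $pw\in\mathcal I'w$ and $puw\in\mathcal Iw$, some coordinate $x$ of $w$ satisfies $px\ne pux$. Put $x'=ux$. Then $ux=ux'$, so $(x,x')\in P_\pi$. The minimal set $L=\mathcal I'(x,x')$ lies in the orbit closure of $(x,x')$. It contains $(px,px')\notin\Delta$, so it is disjoint from $\Delta$. This proves (1).

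**Part (2).** Choose an idempotent $v\in\mathcal I'$ with $vx=x$. Then $(x,x')$ and $(x',vx')$ belong to $P_\pi$. But $(x,vx')$ lies in $L$, so it is not proximal. ∎

## 4. Proof of Theorem C

We construct a minimal flow on which a Cantor group acts by automorphisms, transitively on each fibre in a dense family. This makes those fibres distal. The Cantor group does not act jointly continuously, which leaves room for weak mixing.

### 4.1. The construction

Let $K=\mathbb F_2^{\mathbb N}$. Let $G$ be the group of topological automorphisms of $K$, with the topology of **pointwise** convergence inherited from $K^K$. The space $G$ is zero-dimensional and Hausdorff. The evaluations $g\mapsto gk$ are continuous, and the left translations $g\mapsto hg$ are homeomorphisms.

**Lemma 5.** *For each $n$, the group $G$ acts transitively on the linearly independent $n$-tuples in $K$.*

*Proof.* Let $k_1,\dots,k_n$ be independent. Their restrictions to some finite set of coordinates are independent. So there is a linear map $\chi:K\to\mathbb F_2^n$, depending on finitely many coordinates, that sends $k_i$ to the $i$-th unit vector. Topologically,
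$$K=\langle k_1,\dots,k_n\rangle\oplus\ker\chi,\qquad \ker\chi\cong K.$$
Hence some element of $G$ sends $k_1,\dots,k_n$ to the first $n$ unit vectors of $K$. ∎

Let $B=\mathbb N^{\mathbb N}$. This space is homogeneous, and every nonempty clopen subset of it is homeomorphic to $B$. Put
$$D=G\times B,\qquad \Omega=D\times K,$$
and let $\operatorname{pr}:\Omega\to D$ be the projection. For $k\in K$, define a homeomorphism of $\Omega$ by
$$r_k(g,b,x)=(g,b,x+gk).$$

Let $T$ be the group of all homeomorphisms $t$ of $\Omega$ that commute with every $r_k$ and satisfy $\operatorname{pr}\circ t=t'\circ\operatorname{pr}$ for some homeomorphism $t'$ of $D$. It contains all the maps
$$(g,b,x)\mapsto(hg,\varphi b,hx+c),\qquad h\in G,\ \varphi\in\operatorname{Homeo}(B),\ c\in K.\tag{$**$}$$

Let $X$ and $Y$ be the Stone spaces of the algebras of **all** clopen subsets of $\Omega$ and $D$, respectively. They contain $\Omega$ and $D$ as dense subspaces. Their clopen subsets are the closures $\overline C$ of the clopen subsets $C$ of $\Omega$ and $D$.

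The action of $T$ extends to $X$ and $Y$. The map $\operatorname{pr}$ extends to a factor map $\pi:X\to Y$. Each $r_k$ extends to an automorphism of the flow $X$.

### 4.2. Openness and fibres

Since $K$ is compact, $\operatorname{pr}C$ is clopen whenever $C\subseteq\Omega$ is clopen. Also $\pi(\overline C)=\overline{\operatorname{pr}C}$. This has three consequences.

First, $\pi$ is open.

Second, $\pi^{-1}(d)=\{d\}\times K$ for $d\in D$. Indeed, a point $z\in X$ outside the compact set $\{d\}\times K$ has a clopen neighbourhood $\overline C$ that misses this set. Then $\pi z\in\overline{\operatorname{pr}C}$, while $d\notin\overline{\operatorname{pr}C}$.

Third, $D\times K^n$ is dense in $R^n_\pi$. Indeed, suppose that $\overline{C_1}\times\dots\times\overline{C_n}$ meets $R^n_\pi$. Then $\bigcap_i\overline{\operatorname{pr}C_i}$ is a nonempty clopen set, so it contains some $d\in D$. Every $C_i$ then meets $\{d\}\times K$.

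### 4.3. Minimality

It suffices to show that finitely many $T$-translates of any nonempty clopen subset of $\Omega$ cover $\Omega$. Their closures then cover $X$.

Such a subset contains a nonempty product $U\times O\times V$, where $O\subsetneq B$ and $V\subseteq K$ are clopen and
$$U=\{g:(gk_1,\dots,gk_m)\in P\}$$
for some $k_i\in K$ and some clopen $P\subseteq K^m$. Finitely many translates of $V$ cover $K$. By $(**)$, it is therefore enough to cover $\Omega$ by finitely many translates of $U\times O\times K$.

The sets $h^{-1}U=\{g:(gk_i)_i\in h^{-1}P\}$, for $h\in G$, cover $G$. Since $K^m$ is second countable, countably many of them suffice. So $G$ is a disjoint union of clopen sets $A_j$, $j\in\mathbb N$, possibly empty, with $h_jA_j\subseteq U$ for suitable $h_j\in G$.

Partition $O$ into nonempty clopen sets $O_j$, $j\in\mathbb N$, and choose homeomorphisms $\varphi_j:B\setminus O\to O_j$. Put
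$$C_j=A_j\times(B\setminus O)\times K,\qquad C'_j=h_jA_j\times O_j\times K.$$
All these sets are clopen and pairwise disjoint. The union of the $C_j$ is $G\times(B\setminus O)\times K$. The union of the $C'_j$ is also clopen, because the $O_j$ form a clopen partition of $O$.

Define $s$ on $C_j$ by
$$s(g,b,x)=(h_jg,\varphi_jb,h_jx)\in C'_j.$$
On $C'_j$ let $s$ be the inverse of this map, and elsewhere let $s$ be the identity. Then $s$ is a homeomorphism. It covers an involution of $D$ and commutes with every $r_k$, so $s\in T$. Moreover,
$$s(U\times O\times K)\supseteq G\times(B\setminus O)\times K.$$
Composing $s$ with a map $(**)$ that interchanges $O$ and $B\setminus O$ gives a second translate, which covers $G\times O\times K$. Thus $X$ is minimal, and so is $Y$.

### 4.4. Distal fibres

Let $d=(g,b)\in D$ and $z=(d,0)$. Since $g$ is onto, every point of $\pi^{-1}(d)$ has the form $r_kz$. Hence every $n$-tuple in this fibre lies in a set
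$$\{(r_{k_1}z',\dots,r_{k_n}z'):z'\in X\}.$$
This set is an isomorphic copy of $X$, so it is minimal.

Thus all points of $D\times K^n$ are almost periodic, and by §4.2 they are dense in $R^n_\pi$. An almost periodic pair of distinct points is not proximal. This proves (1) and the density assertion in (2).

### 4.5. Topological transitivity

It suffices to prove topological transitivity on the dense invariant subset $D\times K^n$ of $R^n_\pi$. Any two nonempty open subsets of it contain nonempty open products $U\times O\times V$ and $U'\times O'\times V'$, where $V,V'\subseteq K^n$.

We may assume that membership of $g$ in $U$ or in $U'$ depends only on the values $gk_1,\dots,gk_m$, for one fixed tuple $(k_i)$. Passing to a basis of its span, we may take this tuple to be linearly independent.

Choose $g\in U$ and $g'\in U'$. Finite-dimensional subspaces of $K$ are finite, and $K$ has no isolated points. So there are $x\in V$ and $x'\in V'$ such that both tuples
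$$(gk_1,\dots,gk_m,x_1,\dots,x_n),\qquad (g'k_1,\dots,g'k_m,x'_1,\dots,x'_n)$$
are linearly independent. By Lemma 5, some $h\in G$ sends the first tuple to the second. Then $hg\in U'$ and $hx=x'$.

Choose $\varphi\in\operatorname{Homeo}(B)$ with $\varphi O\cap O'\neq\emptyset$. The map $(**)$ with these $h,\varphi$ and with $c=0$ sends a point of the first product into the second. This proves (2).

Finally we use Bronstein's characterization of PI extensions, which holds without metrizability ([Wo]; see also [Dai, Theorem 3.10]). It states that $\pi$ is PI if and only if every topologically transitive subflow of $R_\pi$ with dense almost periodic points is minimal. Here $R_\pi$ is itself such a subflow, and it properly contains $\Delta$. So $\pi$ is not PI. ∎

## 5. Proof of Theorem D

Let $A$ be a nonzero prime C\*-algebra. Ideals are closed and two-sided. Let $Q$ be the weak\* compact convex set of positive functionals of norm at most $1$. Its nonzero extreme points are the pure states.

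For a pure state $\phi$, let $P_\phi$ be the kernel of its GNS representation. Then $\phi$ annihilates an ideal $I$ exactly when $I\subseteq P_\phi$. We use two standard facts [Di77, 3.4.11 and 3.4.13]:

- the map $\phi\mapsto P_\phi$ from the pure states onto $\operatorname{Prim}A$ is open;
- $\operatorname{Prim}A$ is a Baire space.

The proper closed subsets of $\operatorname{Prim}A$ are the hulls $\{P:I\subseteq P\}$ of the nonzero ideals $I$. They are nowhere dense because $A$ is prime.

A *$\kappa$-face* is a face of $Q$ that is a $\kappa$-set and does not contain $0$. For example, the points of $Q$ that maximize a given nonzero positive element of $A$ form an $\aleph_0$-face.

Suppose that a $\kappa$-face $F$ does not annihilate an ideal $I$. Choose a positive $a\in I$ with $\max_{\phi\in F}\phi(a)>0$. The maximizers form a $\kappa$-face inside $F$, none of whose members annihilates $I$. Call this *shrinking $F$ away from $I$*.

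Assume that $A$ is not simple. Then some pure state annihilates a nonzero ideal. So there is a least infinite cardinal $\lambda$ such that some $\lambda$-face $F$ annihilates a nonzero ideal $I$.

We claim that $\operatorname{Prim}A$ is not a union of $\lambda$ proper closed sets. For $\lambda=\aleph_0$ this is the Baire property. Otherwise, let $(I_\alpha)_{\alpha<\lambda}$ be nonzero ideals, and start with any $\aleph_0$-face. At stage $\alpha$ we have an $(\aleph_0+|\alpha|)$-face. By the minimality of $\lambda$ it does not annihilate $I_\alpha$, so we shrink it away from $I_\alpha$. At limit stages we take intersections. The intersection of all these faces is a nonempty closed face. Any of its extreme points is a pure state $\phi$ such that $P_\phi$ contains no $I_\alpha$. This proves the claim.

Let $(V_i)_{i<\lambda}$ be an open neighbourhood base of $F$ in $Q$. Since $F$ contains a pure state, each set
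$$O_i=\{P_\phi:\phi\in V_i\text{ pure}\}$$
is nonempty and open. By the claim, there is $P\in\bigcap_iO_i$ with $I\not\subseteq P$.

The closed set $\{\phi\in Q:\phi(P)=0\}$ meets every $V_i$, so it meets $F$. Hence a nonzero functional annihilates $P+I$. Therefore $P\subsetneq P+I\subsetneq A$, and the primitive ideal $P$ is not maximal. ∎
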